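\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\oV}{\overline V}
\newcommand{\GG}{\mathcal G}
\newcommand{\XY}{\mathsf E_\xi}
\newcommand{\wt}{\widetilde}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\cov}{t_{\rm cov}}
\newcommand{\hit}{t_{\rm hit}}

\begin{document}

\title[Uniform coupling of local time and free field]{Uniform coupling of random walk local time with the Gaussian Free Field on general graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the Gaussian Free Field $h$ on a finite graph with the local time $L_t$ of a continuous-time random walk run until it has spent time $t$ at the root. On every graph of bounded degree, and at all times past a constant multiple of the cover time, we couple $\sqrt{L_t}-\sqrt t$ with $h$ at all vertices at once. The error is $R/\sqrt t$ up to the square root of a logarithm, where $R$ is the largest effective resistance to the root. No coupling improves on $R/\sqrt t$ even at one vertex. On lattices the logarithm is absent, so that in two dimensions the two fields stay within a constant of each other from $1+\epsilon$ times the cover time on. The proof transports the law of the local time along a vector field that is bounded with the help of Ginibre's inequality. We also find the maximal local time on an arbitrary graph: at any time $T$ much larger than the maximal hitting time, the largest occupation density is asymptotic to $(\sqrt T+\sqrt{\cov})^2$.
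\end{abstract}

\maketitle

\section{Introduction and results}

Take a finite connected graph with $n\ge2$ vertices, put a conductance $c_{xy}=c_{yx}>0$ on each edge and single out a root $\varrho$. Write $\oV$ for the vertex set, $V:=\oV\smallsetminus\{\varrho\}$, and $c_{\min}$ for the smallest edge conductance; $c_{xy}:=0$ when $xy$ is not an edge. Let $X$ be the Markov chain that starts at $\varrho$ and jumps from $x$ to $y$ at rate $c_{xy}$. Let $\ell_s(x)$ be the time it spends at $x$ up to time $s$, and let $L_t$ be the field $\ell_s$ at the moment when $\ell_s(\varrho)$ reaches $t$.

Let $A$ be the $V\times V$ matrix with $A_{xx}:=\sum_{y\in\oV}c_{xy}$ and $A_{xy}:=-c_{xy}$ for $x\ne y$, and set $G:=A^{-1}$. The \emph{Gaussian Free Field} (GFF) is the centered Gaussian field $h$ with covariance $G/2$ on $V$ and $h(\varrho)=0$. Our estimates involve two numbers,
\begin{equation}
R:=\max_{x\in V}G(x,x)\qquad\text{and}\qquad M:=E\max_{x\in\oV}h(x).
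\end{equation}
The first is the largest effective resistance to the root. The second locates the cover time: when $M^2\gg R$, the walk has visited every vertex at $t\approx M^2$ \cite{DLP,Zhai}.

The two fields are linked by the isomorphism theorem of \cite{EKMRS},
\begin{equation}\label{E:iso}
L_t+(h')^2=(\sqrt t+h)^2,
\end{equation}
where $h'$ is a second GFF, independent of the walk. Abe and Biskup \cite{AB25} used \eqref{E:iso} on a regular tree to replace $\sqrt{L_t}$ by a GFF in the last few generations, and so found that the two fields have the same shape near their maxima. The replacement is only local. Over the whole graph, and for $t\ge M^2$, \eqref{E:iso} makes $\sqrt{L_t}-\sqrt t$ and $h$ differ by order $M^2/\sqrt t$. At times comparable to the cover time this is as large as the field $h$ itself. We show here that the large discrepancy is a defect of the coupling \eqref{E:iso}, and that the laws of the two fields are much closer.

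\subsection{The uniform coupling}
Our main result improves $M^2$ to
\begin{equation}
R_\star:=R\sqrt{\log(e+M^2/R)}.
\end{equation}

\begin{theorem}\label{thm-1}
For each $\epsilon\in(0,1)$ there are $C,c\in(0,\infty)$ such that the following holds. For every network as above and every $t$ with
\begin{equation}\label{E:hyp}
M\le(1-\epsilon)\sqrt t\qquad\text{and}\qquad \epsilon^2c_{\min}\,t\ge110\log n,
\end{equation}
there is a coupling of $L_t$ and $h$ under which
\begin{equation}\label{E:main}
P\biggl(\,\max_{x\in\oV}\Bigl|\sqrt{L_t(x)}-\sqrt t-h(x)\Bigr|>C\,\frac{R_\star}{\sqrt t}\biggr)\le Ce^{-ct/R}.
\end{equation}
\end{theorem}

On a graph with unit conductances and degrees at most $D$, Lemma~\ref{lem-gauss} below gives $\log n\le CDM^2$. The theorem thus applies to every graph of bounded degree from a constant multiple of the cover time on. When $c_{\min}M^2\gg\log n$, it applies from any multiple larger than one. The error in \eqref{E:main} is $o(M)$ whenever $R=o(M^2)$.

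Two features of the statement cannot be improved. First, if $\sqrt t\le(1-\epsilon)M$ and $R=o(M^2)$, then $\min(\sqrt t+h)\le-(\epsilon+o(1))M$, and no coupling has error $o(M)$. Second, at a vertex with $G(x,x)=R$, \eqref{E:iso} gives
\begin{equation}
E\sqrt{L_t(x)}=\sqrt t-\bigl(\tfrac14+o(1)\bigr)\frac R{\sqrt t},\qquad t/R\to\infty.
\end{equation}
So $R_\star$ cannot be replaced by $o(R)$, even if the maximum in \eqref{E:main} is reduced to this one vertex.

\subsection{Lattices}
A bound on the heat kernel removes the logarithm.

\begin{theorem}\label{thm-2}
Suppose that, for some $C_0<\infty$ and $d\in\{2,3\}$,
\begin{equation}\label{E:heat}
e^{-sA}(x,y)\le C_0\bigl(s^{-d/2}+n^{-1}\bigr),\qquad s>0,\ x,y\in V.
\end{equation}
Then Theorem~\ref{thm-1} holds with $R_\star$ replaced by $R+\log n$ if $d=2$ and by $R+1$ if $d=3$. The constants now depend also on $C_0$.
\end{theorem}

Boxes and tori in three or more dimensions satisfy \eqref{E:heat} with $d=3$ and have $R=O(1)$, so there the error is $O(t^{-1/2})$. Planar boxes and tori of side $N$ satisfy it with $d=2$ and have $R=O(\log N)$ and $M\sim\pi^{-1/2}\log N$; see \cite{BDG}, and \cite{DPRZ04} with \eqref{E:cover} below. We thus get:

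\begin{corollary}\label{cor-2d}
Consider the torus $(\mathbb Z/N\mathbb Z)^2$, or an $N\times N$ box in $\mathbb Z^2$ with its complement collapsed to the root, with unit conductances. For each $\vartheta>1$ there are $C,c\in(0,\infty)$ such that, for all large $N$ and all $t\ge\frac\vartheta\pi(\log N)^2$, some coupling obeys
\begin{equation}
P\biggl(\,\max_{x}\Bigl|\sqrt{L_t(x)}-\sqrt t-h(x)\Bigr|>C\,\frac{\log N}{\sqrt t}\biggr)\le CN^{-c}.
\end{equation}
\end{corollary}

The error here is bounded. Every functional that is Lipschitz in the supremum norm therefore has the same value for the two fields up to $O(1)$. Examples are all order statistics, the height at which level sets cross the box, and logarithms of distances or resistances computed from exponentials of the field. For $t\gg(\log N)^2$ the error tends to zero, while the error in \eqref{E:iso} does so only for $t\gg(\log N)^4$.

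\subsection{The most visited site}
For the maximum alone we need neither condition in \eqref{E:hyp}, and we can go far below the cover time.

\begin{theorem}\label{thm-3}
There are absolute constants $C,c\in(0,\infty)$ such that, for every network and all $t,u>0$, the coupling \eqref{E:iso} obeys
\begin{equation}
P\biggl(\Bigl|\,\max_{\oV}\sqrt{L_t}-\sqrt t-\max_{\oV}h\Bigr|>u\,(\sqrt t+M)\frac Rt\biggr)\le Ce^{-cu}+Ce^{-ct/R}.
\end{equation}
\end{theorem}

This has a formulation free of Gaussian fields. Let the simple random walk on a finite connected graph jump at total rate one. Let $\mathcal T_T(x)$ be the time it spends at $x$ up to time $T$, divided by the stationary probability of $x$. Write $\cov$ for the expected cover time and $\hit$ for the largest expected hitting time.

\begin{corollary}\label{cor-freq}
Along any sequence of graphs, starting points and times with $T/\hit\to\infty$,
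\begin{equation}\label{E:freq}
\frac{\max_x\mathcal T_T(x)}{(\sqrt T+\sqrt{\cov})^2}\longrightarrow1\quad\text{in probability}.
\end{equation}
If $\hit=o(\cov)$ and $\delta\in(0,1)$, then the first time $T>0$ at which $\min_x\mathcal T_T(x)\ge\delta\max_x\mathcal T_T(x)$ is asymptotic in probability to
\begin{equation}\label{E:blanket}
\biggl(\frac{1+\sqrt\delta}{1-\sqrt\delta}\biggr)^2\cov.
\end{equation}
\end{corollary}

For $\hit\ll T\ll\cov$, \eqref{E:freq} says that $\max\mathcal T_T\sim\cov$. To leading order, the most visited site and the cover time are thus governed by the same constant on every graph. In the plane this is the constant $4/\pi$ that appears in both \cite{DPRZ01} and \cite{DPRZ04}.

\section{Connections, discussion and outline}

We now place the results among earlier work, record the facts we take from it, and describe how the coupling is built.

\subsection{Local time and the free field}
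Ding, Lee and Peres \cite{DLP} showed on all graphs that the cover time is within constant factors of $|E|M^2$, where $E$ is the edge set. They also proved the conjecture of Winkler and Zuckerman \cite{WZ} that blanket times are of the same order; \eqref{E:blanket} gives the exact constant for the strong blanket time in continuous time. The constant for the cover time was found by Ding \cite{Ding} for trees and bounded-degree graphs, and by Zhai \cite{Zhai} in general. Zhai's argument, which is closely related to the work of Lupu \cite{Lupu}, bounds $\sqrt{L_t}$ stochastically from above by $(\sqrt t+h)^+$. Theorem~\ref{thm-1} supplies a matching bound from below for the whole field, and Theorem~\ref{thm-3} does so for the maximum.

Sharp lower bounds on large local times have so far relied on the geometry of the graph. See Dembo, Peres, Rosen and Zeitouni \cite{DPRZ01}, Abe \cite{A15}, Jego \cite{Jego} and Abe and Biskup \cite{AB22} for planar graphs, and \cite{A18,BL,AB25} for regular trees. The same is true of the recent limit laws for planar cover times \cite{LS,Zhou,DRZ}. On a tree, $\sqrt{L_t}$ evolves along each branch as a Bessel process, and a uniform coupling can be obtained from the driving Brownian motions. That route is closed once the graph has cycles. A model for the kind of statement we prove is the bounded coupling of the sine-Gordon field to the GFF by Bauerschmidt and Hofstetter \cite{BH}.

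Our results have limits. Theorem~\ref{thm-3} is informative only for $t\gg R$, so it does not reach the fixed-$t$ regime of \cite{AB25}. On dense graphs, the second condition in \eqref{E:hyp} asks for more than the cover time. We do not know whether this condition, or the logarithm in $R_\star$, can be dropped in general.

\subsection{Proof baseline}
We use three standard inputs.

\begin{lemma}[Isomorphism theorem \cite{EKMRS}]\label{lem-iso}
If $h'$ is a GFF independent of the walk, then $L_t+(h')^2$ has the law of $(\sqrt t+h)^2$. Sampling $h$ from its conditional law given $(\sqrt t+h)^2$ makes \eqref{E:iso} hold pointwise.
\end{lemma}

\begin{lemma}[Gaussian bounds]\label{lem-gauss}
We have $R\le4\pi M^2$ and $P(\pm(\max h-M)>u)\le e^{-u^2/R}$ for $u>0$. If the effective resistances between distinct points of $N\subseteq\oV$ are at least $r$, then $\log|N|\le CM^2/r$ with $C$ absolute.
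\end{lemma}

The first bound is $M\ge Eh(x)^+$. The others are Gaussian concentration and Sudakov's inequality; see \cite[Chapter~3]{LT}.

\begin{lemma}[Ginibre's inequalities \cite{Gin}]\label{lem-gin}
Let $\mathsf E$ be the expectation for angles $(\theta_x)_{x\in V}$ with density proportional to $\exp\{\sum_{xy}J_{xy}\cos(\theta_x-\theta_y)\}$, where $J_{xy}\ge0$ and $\theta_\varrho:=0$. For all $p,p'\in\mathbb Z^V$,
\begin{equation}\label{E:gin}
\mathsf E\bigl(\cos(p\cdot\theta)\cos(p'\cdot\theta)\bigr)\ge\mathsf E\cos(p\cdot\theta)\;\mathsf E\cos(p'\cdot\theta).
\end{equation}
In particular, $\mathsf E\cos\theta_x$ is non-decreasing in $J$, and
\begin{equation}\label{E:gin2}
\mathsf E\cos(\theta_x-\theta_y)\ge\mathsf E\cos\theta_x\;\mathsf E\cos\theta_y.
\end{equation}
\end{lemma}

For \eqref{E:gin2} one adds to \eqref{E:gin} the bound $\mathsf E(\sin\theta_x\sin\theta_y)\ge0$. It follows by expanding the density into monomials in sines and cosines, all of which have non-negative integrals.

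\subsection{Strategy for the coupling}
By Le Jan's isomorphism \cite{LJ11}, the term $(h')^2$ in \eqref{E:iso} is the occupation field of a Poisson soup of loops. A loop deposits its time very unevenly, which is why \eqref{E:iso} is poor in the supremum norm. We add the loops gradually, using a growing killing rate $m$ to decide which are present, and keep track only of the \emph{law} of the total field. These laws solve a continuity equation. We couple them by following its velocity field, in which the contribution of the loops is averaged over all configurations compatible with the total.

With $G_m:=(A+m)^{-1}$, the velocity at $x$ should be close to
\begin{equation}
\sum_y\dot m_yG_m(x,y)^2=-\frac{d}{ds}G_{m(s)}(x,x),
\end{equation}
which integrates to at most $R$. The exact velocity is a ratio of oscillatory integrals. Ginibre's inequality bounds it by the same sum with one factor $G_m$ replaced by the Green function of a random non-reversible chain. An elliptic estimate and a suitable choice of $s\mapsto m(s)$ then control the integral.

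Several ingredients come from elsewhere. Formulas for the density of local times in terms of angles or of Eulerian currents are due to Luttinger \cite{Lut}, Brydges, van der Hofstad and K\"onig \cite{BHK}, Le Jan \cite{LJ15}, and Huang, Kious, Sidoravicius and Tarr\`es \cite{HKST}. Reading off long-range order for a spin system from a GFF conditioned on its modulus is an idea used in \cite{DGRSY,AGS}. The elliptic estimate follows Stampacchia \cite{St}. The splitting behind Theorem~\ref{thm-3} is a form of the Poisson--Dirichlet partition of the local time at a vertex among loops \cite{LJ11}, which is applied to thick points in \cite{ABJL}.

\subsection{Outline}
Section~\ref{sec-3} derives Theorems~\ref{thm-1} and~\ref{thm-2} from two propositions. These are proved in Sections~\ref{sec-4} and~\ref{sec-5}. Section~\ref{sec-6}, which is independent of the other three, treats the most visited site.

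\section{Construction of the coupling}\label{sec-3}

Fix $\epsilon$ and $t$ obeying \eqref{E:hyp}. We call a quantity \emph{negligible} if it is at most $Ce^{-ct/R}$, with $C,c\in(0,\infty)$ depending only on $\epsilon$. Vectors in $[0,\infty)^V$ are identified with diagonal matrices, and $\|\cdot\|$ is the supremum norm.

\subsection{The interpolating laws}
For a finite measure $\eta$ on $[0,\infty)^V$, let $\hat\eta(\lambda):=\int e^{-\langle\lambda,\xi\rangle}\eta(d\xi)$. For $m,\lambda\in[0,\infty)^V$, set
\begin{equation}
G_m:=(A+m)^{-1}\qquad\text{and}\qquad D_m(\lambda):=\frac{\det(A+m+\lambda)}{\det(A+m)}.
\end{equation}
We need positive measures $\sigma_m$, $\pi^m_{xy}$ and $\kappa_m$ with
\begin{equation}
\hat\sigma_m=D_m^{-1/2},\qquad\hat\pi^m_{xy}(\lambda)=G_{m+\lambda}(x,y),\qquad\hat\kappa_m=D_m/D_0.
\end{equation}
The first is the law of the square of a centered Gaussian field with covariance $G_m/2$. With $P^x$ the law of the walk started at $x$ and $\tau_\varrho$ the hitting time of the root, the Feynman--Kac formula identifies the second as
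\[
\pi^m_{xy}(d\xi)=e^{-\langle m,\xi\rangle}\int_0^\infty P^x(X_s=y,\,s<\tau_\varrho,\,\ell_s\in d\xi)\,ds.
\]
For the third, let $\Pi(d\xi):=\sum_x\int_0^\infty P^x(X_s=x,\,s<\tau_\varrho,\,\ell_s\in d\xi)\,ds/s$. Then
\[
\log D_m(\lambda)=\int_0^\infty\operatorname{tr}\bigl(e^{-s(A+m)}-e^{-s(A+m+\lambda)}\bigr)\frac{ds}s=\int e^{-\langle m,\xi\rangle}\bigl(1-e^{-\langle\lambda,\xi\rangle}\bigr)\Pi(d\xi),
\]
so $\kappa_m$ is the compound Poisson law with L\'evy measure $(1-e^{-\langle m,\xi\rangle})\Pi(d\xi)$.

Let $\nu_0$ be the law of $L_t$ on $V$ and put $\nu_m:=\nu_0*\kappa_m$. Let $\nu_\infty$ be the law of $|\phi|^2$, where $\phi:=\sqrt t+h+ih''$ for independent GFFs $h$ and $h''$. By Lemma~\ref{lem-iso},
\begin{equation}\label{E:conv}
\nu_0*\sigma_0\text{ is the law of }(\sqrt t+h)^2\qquad\text{and}\qquad\nu_m*\sigma_m*\sigma_m=\nu_\infty.
\end{equation}

A \emph{schedule} is a continuous, piecewise linear map $s\mapsto m(s)$ from $[0,\infty)$ to $[0,\infty)^V$ whose coordinates start at zero, do not decrease and tend to infinity. Given a schedule, we write $m$ for $m(s)$ and set
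\begin{equation}
\gamma_{s,x}:=\sum_{y\in V}\dot m_y\,G_m(x,y)\,\pi^m_{xy}.
\end{equation}

\begin{lemma}\label{lem-cont}
Let $\alpha>0$ and let $\eta_s$ be finite measures on $[0,\infty)^V$ such that $\hat\eta_s/D_{m(s)}^\alpha$ does not depend on $s$. Then $s\mapsto\eta_s$ is weakly continuous and, in the sense of distributions on $(0,\infty)\times\mathbb R^V$,
\begin{equation}
\partial_s\eta_s+\alpha\sum_{x\in V}\partial_{\xi_x}(\eta_s*\gamma_{s,x})=0.
\end{equation}
\end{lemma}

\begin{proof}
The resolvent identity gives
\[
\partial_s\log D_m(\lambda)=\sum_y\dot m_y\bigl(G_{m+\lambda}-G_m\bigr)(y,y)=-\sum_x\lambda_x\hat\gamma_{s,x}(\lambda).
\]
Multiplying a Laplace transform by $\lambda_x$ amounts to applying $\partial_{\xi_x}$, and a tempered distribution supported in $[0,\infty)^V$ is determined by its Laplace transform.
\end{proof}

\subsection{Two technical propositions}
Given $\xi\in(0,\infty)^V$, put $\xi_\varrho:=t$ and let $\XY$ be the expectation from Lemma~\ref{lem-gin} with the coupling $2c_{xy}\sqrt{\xi_x\xi_y}$ on each edge $xy$. This is the conditional law of the arguments of $\phi$ given $|\phi|^2=\xi$. Set $a:=\epsilon\sqrt t/3$ and
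\begin{equation}
\GG:=\bigl\{\xi\colon\ \xi_x\ge a^2\text{ and }\XY\cos\theta_x\ge\epsilon/18\text{ for all }x\in V\bigr\}.
\end{equation}
The set $\GG$ is closed and, by Lemma~\ref{lem-gin}, increasing.

For an array $q=(q_{xy})$ indexed by the directed edges, let $A^q$ be the $V\times V$ matrix with $A^q_{xx}:=\sum_{y\in\oV}q_{xy}$ and $A^q_{xy}:=-q_{xy}$ for $x\ne y$.

\begin{definition}
Let $\Lambda\ge1$. A matrix $\wt G$ is \emph{$\Lambda$-comparable to $G_m$} if $\wt G=(A^q+m)^{-1}$ for some $q\ge0$ and if, for all $\mu\in[0,\infty)^V$ and $r\ge0$, the function $w:=(\wt G\mu-r)^+$ obeys
\begin{equation}\label{E:comp}
\langle w,(A+m)w\rangle\le\Lambda\langle\mu,w\rangle.
\end{equation}
\end{definition}

Such a $\wt G$ is the Green function of a killed Markov chain, which need not be reversible. The first proposition bounds the velocity in terms of these Green functions.

\begin{proposition}[Velocity bound]\label{prop-vel}
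On $(0,\infty)^V$, the measures $\nu_m$ and $\nu_m*\pi^m_{xy}$ have densities $f_m>0$ and $f^{xy}_m$ that are smooth in $(m,\xi)$. For all $m$, all $\xi\in\GG$ and all $b\ge\|\xi\|^{1/2}$, there is a random matrix $\wt G$, a.s.\ $(4b^2/a^2)$-comparable to $G_m$, such that
\begin{equation}
f_m^{xy}(\xi)\le\frac{648}{\epsilon^2}\,\frac ba\,f_m(\xi)\,E\wt G(x,y),\qquad x,y\in V.
\end{equation}
\end{proposition}

The second provides a schedule that works for all of them.

\begin{proposition}[Choice of schedule]\label{prop-sch}
There are a schedule and a function $\beta\ge0$ with $\int_0^\infty\beta(s)ds\le CR_\star$, where $C$ is absolute, such that
\begin{equation}\label{E:cost}
\max_{x\in V}\sum_{y\in V}\dot m_y\,G_m(x,y)\,\wt G(x,y)\le\Lambda\beta(s)
\end{equation}
for a.e.\ $s$, all $\Lambda\ge1$ and all $\wt G$ that are $\Lambda$-comparable to $G_{m(s)}$. Under \eqref{E:heat}, the same holds with $R_\star$ replaced as in Theorem~\ref{thm-2} and with $C$ depending on $C_0$.
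\end{proposition}

\subsection{Long-range order of the angles}
The flow will be started near $\nu_\infty$, so we need $|\phi|^2$ to lie well inside $\GG$.

\begin{lemma}\label{lem-lro}
Outside an event of negligible probability, $|\phi|^2\le9t$ on $V$ and $|\phi|^2-\epsilon^2t/3\in\GG$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the event that $\|h\|,\|h''\|\le\sqrt t-2a$. By \eqref{E:hyp} and Lemma~\ref{lem-gauss}, $P(\mathcal A^c)\le4e^{-a^2/R}$. Put $\psi:=\phi-a$. On $\mathcal A$ we have $\operatorname{Re}\psi\ge a$ and $|\psi|\le|\phi|\le3\sqrt t$. Hence $\cos\arg\psi\ge\epsilon/9$ and $|\phi|^2\ge|\psi|^2+3a^2=|\psi|^2+\epsilon^2t/3$.

Given $|\psi|^2=\xi$, the arguments of $\psi$ have the law $\XY$, except that the couplings to the root are smaller. By Lemma~\ref{lem-gin}, for all $x\in V$,
\[
\mathsf E_{|\psi|^2}\cos\theta_x\ge E\bigl(\cos\arg\psi(x)\bigm||\psi|\bigr)\ge\epsilon/9-2P\bigl(\mathcal A^c\bigm||\psi|\bigr).
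\]
By Markov's inequality, the right-hand side is at least $\epsilon/18$ outside an event of probability $36P(\mathcal A^c)/\epsilon$. So $|\psi|^2\in\GG$ up to a negligible probability, and $\GG$ is increasing.
\end{proof}

\subsection{Proof of the coupling theorems}
We will use the superposition principle \cite[Theorem~3.4]{AC}. Let $(\eta_s)_{s\in[0,S]}$ be a weakly continuous family of finite positive measures on a Euclidean space that solves $\partial_s\eta_s+\operatorname{div}(v_s\eta_s)=0$, with $\int_0^S\!\int|v_s|\,d\eta_s\,ds<\infty$. The principle states that there is a measure on absolutely continuous solutions of $\dot\xi_s=v_s(\xi_s)$ whose marginal at each time $s$ is $\eta_s$.

\begin{proof}[Proof of Theorems~\ref{thm-1} and~\ref{thm-2} from Propositions~\ref{prop-vel} and~\ref{prop-sch}]
We proceed in four steps.

\smallskip\noindent
\textsl{Step 1: The velocity.} Take a schedule from Proposition~\ref{prop-sch}; under \eqref{E:heat}, take the one with the smaller $\int\beta$. Let $\omega(\xi):=\max\{1,\|\xi\|/9t\}^{3/2}$. The two propositions, used with $b^2:=\max\{9t,\|\xi\|\}$, give a constant $C_1=C_1(\epsilon)$ such that
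\begin{equation}\label{E:flux}
\nu_m*\gamma_{s,x}\le C_1\beta(s)\,\omega\,\nu_m\quad\text{as measures on }\GG,
\end{equation}
for all $x\in V$ and a.e.\ $s$. Put $\Delta:=C_1\int_0^\infty\beta$. If $\Delta\ge\epsilon^2t/4$, then $M^2\le t$ shows that $t/R$ is bounded in terms of $\epsilon$, and \eqref{E:main} is trivial for large $C$. So assume $\Delta<\epsilon^2t/4$.

Since $\sigma_{m(s)}$ tends to the point mass at zero, we can fix $S$ such that a sample from $\sigma_{m(S)}$ has norm at most $\min\{R,\epsilon^2t/24\}$ with probability at least $1-e^{-t/R}$. By \eqref{E:conv} and Lemma~\ref{lem-lro}, the set
\[
\mathcal H:=\bigl\{\xi\colon\ \|\xi\|\le9t,\ \xi-\epsilon^2t/4\in\GG\bigr\}
\]
then carries all but a negligible part of $\nu_{m(S)}$.

\smallskip\noindent
\textsl{Step 2: From $\nu_{m(S)}$ to the local time.} On $(0,\infty)^V$, let $v_s(\xi)$ have the coordinates $\sum_y\dot m_yG_m(x,y)f^{xy}_m(\xi)/f_m(\xi)\ge0$. It is smooth on each linear piece of the schedule, and Lemma~\ref{lem-cont} with $\alpha=1$ reads $\partial_sf_m+\operatorname{div}(f_mv_s)=0$.

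Solve $\dot\xi_s=v_s(\xi_s)$ backward in time from $\xi_S\in\mathcal H$. The coordinates decrease along the way. As long as they have decreased by at most $\epsilon^2t/4$, the solution stays in the compact set $\GG\cap[0,9t]^V$, on which $\|v_s\|\le C_1\beta(s)$ by \eqref{E:flux}. Since $\Delta<\epsilon^2t/4$, it therefore exists down to $s=0$, with $\xi_0\in\GG$ and $\|\xi_S-\xi_0\|\le\Delta$.

By Liouville's formula, $f_{m(s)}(\xi_s)$ times the Jacobian of the flow is constant in $s$. The map $\xi_S\mapsto\xi_0$ thus carries the restriction of $\nu_{m(S)}$ to $\mathcal H$ onto a restriction of $\nu_0$. We conclude that $\nu_0(\GG^c)$ is negligible, and that $\nu_0$ and $\nu_{m(S)}$ can be coupled within distance $\Delta$ up to a negligible probability.

\smallskip\noindent
\textsl{Step 3: From the GFF to $\nu_{m(S)}*\sigma_{m(S)}$.} Let $\nu_0'$ be the restriction of $\nu_0$ to $\GG$ and put $\eta_s:=\nu_0'*\kappa_m*\sigma_m$. Then $\eta_s\le\nu_m*\sigma_m$, and the difference has negligible mass. Since $\hat\eta_s=\hat\nu'_0D_0^{-1}D_m^{1/2}$, Lemma~\ref{lem-cont} applies with $\alpha=1/2$. The measure $\sigma_m$ is equivalent to Lebesgue measure on $[0,\infty)^V$, so $\sigma_m*\gamma_{s,x}\ll\sigma_m$ and hence $\eta_s*\gamma_{s,x}\ll\eta_s$. Let $v_s'$ be the vector of the densities of $\frac12\eta_s*\gamma_{s,x}$ with respect to $\eta_s$.

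Because $\GG$ is increasing, $\nu_0'*\kappa_m*\gamma_{s,x}$ is concentrated on $\GG$. It is also dominated by $\nu_m*\gamma_{s,x}$. Convolving \eqref{E:flux} with $\sigma_m$ therefore gives
\[
\|v'_s\|\,\eta_s\le C_1\beta(s)\,\bar\eta_s,\qquad\text{where}\quad\bar\eta_s:=(\omega\nu_m)*\sigma_m\ge\eta_s.
\]
As $\omega$ is increasing and $\nu_\infty$ dominates $\nu_m$ stochastically, the mass of $\bar\eta_s-\eta_s$ is at most
\[
p:=\nu_0(\GG^c)+\int(\omega-1)\,d\nu_\infty.
\]
Lemma~\ref{lem-gauss} and \eqref{E:hyp} bound $\int\omega^2d\nu_\infty$ by an absolute constant. By the Cauchy--Schwarz inequality and Lemma~\ref{lem-lro}, $p$ is negligible. We have shown that
\[
\int\bigl(\|v_s'\|-C_1\beta(s)\bigr)^+d\eta_s\le C_1\beta(s)\,p.
\]
Under the path measure from the superposition principle, $(\|\xi_S-\xi_0\|-\Delta)^+$ thus integrates to at most $p\Delta$. The paths with $\|\xi_S-\xi_0\|>2\Delta$ have mass at most $p$. So $\nu_0*\sigma_0$ and $\nu_{m(S)}*\sigma_{m(S)}$ can be coupled within distance $2\Delta$ up to a negligible probability.

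\smallskip\noindent
\textsl{Step 4: Gluing.} By the choice of $S$, the laws $\nu_{m(S)}$ and $\nu_{m(S)}*\sigma_{m(S)}$ can be coupled within distance $R$ up to a negligible probability. Glue the three couplings and, using \eqref{E:conv}, sample $h$ given $(\sqrt t+h)^2$. Outside an event of negligible probability,
\[
\bigl\|L_t-(\sqrt t+h)^2\bigr\|\le3\Delta+R,\qquad L_t\ge a^2,\qquad\sqrt t+h\ge0.
\]
It follows that $\|\sqrt{L_t}-\sqrt t-h\|\le(3\Delta+R)/a$, which proves both theorems.
\end{proof}

\section{Bounding the velocity}\label{sec-4}

This section proves Proposition~\ref{prop-vel}. We express the densities first through angles, where Ginibre's inequality is available, and then through currents, where all terms are positive.

\subsection{Angles and currents}
Fix $\xi\in(0,\infty)^V$ and define
\[
z_x:=\sqrt{\xi_x}\,e^{i\theta_x},\qquad q_{xy}:=c_{xy}\frac{z_y}{z_x},\qquad U_x:=\sum_{y\in\oV}(q_{xy}-c_{xy}),
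\]
with $z_\varrho=\sqrt t$. Let $f_\infty$ be the density of $\nu_\infty$, and let $\adj$ denote the adjugate.

\begin{lemma}\label{lem-angle}
On $(0,\infty)^V$, the measures $\nu_m$ and $\nu_m*\pi^m_{xy}$ have the densities
\begin{equation}\label{E:dens}
f_m=f_\infty\frac{\XY\det(A+m+U)}{\det(A+m)},\qquad f_m^{xy}=f_\infty\frac{\XY\adj(A+m+U)_{xy}}{\det(A+m)}.
\end{equation}
\end{lemma}

\begin{proof}
Writing the Gaussian density of $\phi$ in polar coordinates gives
\begin{equation}\label{E:polar}
f_\infty(\xi)=\det A\int\exp\Bigl\{\sum_{x,y\in\oV}c_{xy}\,\xi_x\Bigl(\frac{z_y}{z_x}-1\Bigr)\Bigr\}\prod_{x\in V}\frac{d\theta_x}{2\pi}.
\end{equation}
The integrand is holomorphic in $z\in(\mathbb C\smallsetminus\{0\})^V$, so the integral is unchanged if we take $z_x=r_xe^{i\theta_x}$ with any $r_x>0$. Differentiate in $\xi$ with $r$ fixed and then set $r_x:=\sqrt{\xi_x}$. This shows that $Q(\partial_\xi)f_\infty=f_\infty\,\XY Q(U)$ for every polynomial $Q$.

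By \eqref{E:conv}, the two measures have Laplace transforms $Q(\lambda)\hat\nu_\infty(\lambda)/\det(A+m)$, where $Q(\lambda)$ is $\det(A+m+\lambda)$ and $\adj(A+m+\lambda)_{xy}$, respectively. As distributions they thus equal $Q(\partial_\xi)\nu_\infty/\det(A+m)$.
\end{proof}

With $z$ viewed as a diagonal matrix, we have
\begin{equation}\label{E:gauge}
z^{-1}(A+m+U)z=A^q+m.
\end{equation}
By the all-minors matrix-tree theorem \cite{Ch}, the determinant of $A^q+m$ and all entries of its adjugate are sums over oriented forests. In particular, they are polynomials in $q$ with \emph{non-negative coefficients} and of degree at most one in each $q_{xy}$.

A \emph{current} is an array $k=(k_{xy})$ of non-negative integers on the directed edges such that $\sum_yk_{xy}=\sum_yk_{yx}$ for all $x\in\oV$. Give it the weight
\[
W(k):=\prod_{(x,y)}\frac{(c_{xy}\xi_x)^{k_{xy}}}{k_{xy}!},
\]
and write $k/\xi$ for the array $(k_{xy}/\xi_x)$.

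\begin{lemma}\label{lem-cur}
If a polynomial $F$ has degree at most one in each $q_{xy}$, then
\begin{equation}
\XY F(q)=\frac{\sum_kW(k)F(k/\xi)}{\sum_kW(k)},
\end{equation}
where the sums run over all currents.
\end{lemma}

\begin{proof}
By \eqref{E:polar}, the density of the angles is proportional to $\prod_{(x,y)}e^{\xi_xq_{xy}}$. Expand each factor and use $q\,e^{\xi q}=\sum_{j\ge0}(j/\xi)(\xi q)^j/j!$. The integral over the angles keeps exactly the terms indexed by currents, and for these $\prod(z_y/z_x)^{k_{xy}}=1$.
\end{proof}

Call a current \emph{dense} if $k_{xy}+k_{yx}\ge\frac12a^2c_{xy}$ on every edge.

\begin{lemma}\label{lem-dense}
Let $\xi\ge a^2$ and let $F\ge0$ be a non-decreasing function of the current with $\sum_kW(k)F(k)<\infty$. Then the dense currents contribute at least one half of this sum.
\end{lemma}

\begin{proof}
Fix an edge $xy$ and put $K:=a^2c_{xy}$. Adding one to both $k_{xy}$ and $k_{yx}$ multiplies the weight by
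\[
\frac{c_{xy}^2\xi_x\xi_y}{(k_{xy}+1)(k_{yx}+1)}\ge\frac{4K^2}{(k_{xy}+k_{yx}+2)^2}.
\]
If $k_{xy}+k_{yx}<K/2$, we can do this $j:=\lfloor K/4\rfloor$ times and gain a factor of at least $4$ each time. The resulting map is injective and does not decrease $F$. Such currents thus contribute a fraction at most $4^{-j}$ of the sum. By \eqref{E:hyp}, $K/4\ge\frac{110}{36}\log n\ge1+\log_2n$, so $4^{-j}\le n^{-2}$. There are at most $n^2/2$ edges.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-vel}}
A current that uses every edge in at least one direction defines an irreducible chain on $\oV$, so $\det(A^{k/\xi}+m)>0$ for it. Lemmas~\ref{lem-angle} and~\ref{lem-cur} with \eqref{E:gauge} then show that $f_m>0$. Smoothness is clear from \eqref{E:dens} and \eqref{E:polar}.

Now let $\xi\in\GG$. Abbreviate $\mathsf S:=\adj(A+m+U)_{xy}$ and $\mathsf A_{xy}:=\adj(A^q+m)_{xy}$. The matrix $A+m+U$ is symmetric, so \eqref{E:gauge} gives
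\begin{equation}\label{E:S}
\mathsf S=\frac{z_x}{z_y}\mathsf A_{xy}=\frac{z_y}{z_x}\mathsf A_{yx}.
\end{equation}
In particular, $\mathsf S$ is a combination of the functions $e^{ip\cdot\theta}$ with non-negative coefficients. The law of the angles is invariant under $\theta\mapsto-\theta$, so \eqref{E:gin} applies term by term. With \eqref{E:S} it yields
\begin{equation}\label{E:key}
\begin{aligned}
\XY\mathsf S\;\XY\cos(\theta_x-\theta_y)&\le\XY\bigl(\mathsf S\cos(\theta_x-\theta_y)\bigr)\\
&=\frac12\sqrt{\frac{\xi_x}{\xi_y}}\,\XY\mathsf A_{xy}+\frac12\sqrt{\frac{\xi_y}{\xi_x}}\,\XY\mathsf A_{yx}.
\end{aligned}
\end{equation}
The two terms on the right are equal. Indeed, the reversed current $k^*_{xy}:=k_{yx}$ has $W(k^*)=W(k)$ and $A^{k^*/\xi}+m=\xi^{-1}(A^{k/\xi}+m)^{\sf T}\xi$, so Lemma~\ref{lem-cur} gives $\xi_x\XY\mathsf A_{xy}=\xi_y\XY\mathsf A_{yx}$. By \eqref{E:gin2} and the definition of $\GG$, we get $\XY\mathsf S\le(18/\epsilon)^2(b/a)\,\XY\mathsf A_{xy}$.

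Sample a dense current $k$ with probability proportional to $W(k)\det(A^{k/\xi}+m)$ and set $\wt G:=(A^{k/\xi}+m)^{-1}$. Lemmas~\ref{lem-cur} and~\ref{lem-dense} give
\[
\frac{\XY\mathsf A_{xy}}{\XY\det(A^q+m)}\le\frac{2\sum_{k\text{ dense}}W(k)\adj(A^{k/\xi}+m)_{xy}}{\sum_{k\text{ dense}}W(k)\det(A^{k/\xi}+m)}=2E\wt G(x,y).
\]
Together with \eqref{E:dens}, this is the stated inequality.

It remains to verify \eqref{E:comp}. Let $u:=\wt G\mu$ and $w:=(u-r)^+$, both extended by zero to the root. Where $w_x>0$ we have $u_x\ge w_x$ and $u_x-u_y\ge w_x-w_y$. Multiplying $(A^{k/\xi}+m)u=\mu$ by $\xi w$ and summing thus gives
\[
b^2\langle\mu,w\rangle\ge\sum_{x,y\in\oV}k_{xy}\,w_x(w_x-w_y)+\sum_{x\in V}m_x\xi_xw_x^2.
\]
Since $k$ is a current, the first sum equals $\frac12\sum_{x,y}k_{xy}(w_x-w_y)^2$. Since $k$ is dense and $\xi\ge a^2$, the right-hand side is at least $\frac14a^2\langle w,(A+m)w\rangle$.\qed

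\section{Choosing the schedule}\label{sec-5}

Here we prove Proposition~\ref{prop-sch}. The argument is deterministic. For $\mu\in[0,\infty)^V$ and $S\subseteq V$ we write $\mu(S):=\sum_{y\in S}\mu_y$.

\subsection{An elliptic estimate}
Comparable Green functions need not be pointwise comparable, but they obey the following bound.

\begin{lemma}\label{lem-ell}
Let $\wt G$ be $\Lambda$-comparable to $G_m$ and let $p\in\{2,3\}$. Suppose that $\mu\ge0$ and $\max_x\sum_y\mu_yG_m(x,y)^p\le B$. Then, for all $S\subseteq V$,
\begin{equation}
\|\wt G(\mu1_S)\|\le3\Lambda B^{1/p}\mu(S)^{1-1/p}.
\end{equation}
If $\mu\le Km$ for a number $K$, then also $\|\wt G(\mu1_S)\|\le K$.
\end{lemma}

\begin{proof}
The last claim follows from $(A^q+m)1\ge m$. For the first, let $u:=\wt G(\mu1_S)$, $w:=(u-r)^+$, $S_r:=S\cap\{u>r\}$ and $F(r):=\langle\mu1_{S_r},w\rangle$. The Cauchy--Schwarz inequality and \eqref{E:comp} give
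\[
F(r)^2\le\langle w,(A+m)w\rangle\,\langle\mu1_{S_r},G_m\mu1_{S_r}\rangle\le\Lambda F(r)\,\langle\mu1_{S_r},G_m\mu1_{S_r}\rangle.
\]
By H\"older's inequality, $F(r)\le\Lambda'\mu(S_r)^\zeta$ with $\Lambda':=\Lambda B^{1/p}$ and $\zeta:=2-1/p$. Since $F'(r)=-\mu(S_r)$ for a.e.\ $r$, the function $F^{1-1/\zeta}$ decreases at rate at least $(1-1/\zeta)(\Lambda')^{-1/\zeta}$ while it is positive. As $F(0)\le\Lambda'\mu(S)^\zeta$, it vanishes by $r=\frac\zeta{\zeta-1}\Lambda'\mu(S)^{\zeta-1}$. Here $\frac{\zeta}{\zeta-1}\le3$. This bounds $u$ on the support of $\mu1_S$, and hence everywhere by the maximum principle.
\end{proof}

We apply the lemma through the identity
\begin{equation}\label{E:cake}
\sum_y\mu_yG_m(x,y)\wt G(x,y)=\int_0^\infty\wt G(\mu1_{S(g)})(x)\,dg,
\end{equation}
where $S(g):=\{y\colon G_m(x,y)>g\}$.

\subsection{General networks}
We raise the killing rate in steps. At each vertex, a step either doubles the rate or lowers the Green function by a definite amount.

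\begin{lemma}\label{lem-step}
For all $m\ge0$ and $\delta>0$ there is $\mu$ with $0\le\mu\le m$ and $\max_x\sum_y\mu_yG_m(x,y)^2\le\delta$ such that, for each $y\in V$,
\begin{equation}
\mu_y=m_y\qquad\text{or}\qquad G_{m+\mu}(y,y)\le G_m(y,y)-\delta/2.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu$ maximize $2\delta\mu(V)-\sum_{x,y}\mu_x\mu_yG_m(x,y)^2$ subject to $0\le\mu\le m$, and set $H(x):=\sum_y\mu_yG_m(x,y)^2$. Optimality gives $H(y)\le\delta$ where $\mu_y>0$, and $H(y)\ge\delta$ where $\mu_y<m_y$.

For $y$ in the support of $\mu$, $G_m(x,y)$ is the average of $G_m(\cdot,y)$ with respect to the distribution of the point where the killed walk from $x$ first hits this support. That distribution has mass at most one, so Jensen's inequality extends $H\le\delta$ to all of $V$.

Finally, $\mu\le m$ implies $\mu^{1/2}G_m\mu^{1/2}\le1$ as quadratic forms. Hence
\[
G_m-G_{m+\mu}=G_m\mu^{1/2}\bigl(1+\mu^{1/2}G_m\mu^{1/2}\bigr)^{-1}\mu^{1/2}G_m\ge\tfrac12G_m\mu G_m
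\]
as quadratic forms. The diagonal entry of the last matrix at $y$ is $H(y)/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-sch} for general networks]
The schedule consists of stages $j=0,1,\dots$, each made of finitely many steps. A step adds a vector $\mu$ to $m$ at constant speed over a unit of time. With $r:=2^{-j}R$, stage $j$ starts from an $m$ with $\max_xG_m(x,x)\le r$. The entries of $G_m$ decrease in $m$ and are bounded by the diagonal ones, so they are at most $r$ throughout the stage.

Let $N\subseteq V$ be a maximal set whose mutual effective resistances, in the original network, exceed $r/4$. Set $K:=\lceil\log_2(4|N|)\rceil$ and $\delta:=r/K$. By Lemma~\ref{lem-gauss}, $2\le K\le C(1+M^2/r)$.

The first step adds $\mu:=(r|N|)^{-1}1_N$. Lemma~\ref{lem-ell} with $p=2$ and $B=r$ bounds \eqref{E:cake} by $3\Lambda r$ during this step.

Then come $3K$ steps given by Lemma~\ref{lem-step}. During each of them, $\mu\le m$ and we may take $B=\delta$. We split \eqref{E:cake} at $g=\delta$ and use the two bounds of Lemma~\ref{lem-ell}. Since $\int_0^\infty g\,\mu(S(g))\,dg\le\delta$, the Cauchy--Schwarz inequality bounds \eqref{E:cake} by
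\[
\delta+3\Lambda\sqrt\delta\int_\delta^r\sqrt{\mu(S(g))}\,dg\le\delta+3\Lambda\delta\sqrt{\log K}.
\]
So \eqref{E:cost} holds with a function $\beta$ whose integral over the stage is at most $Cr\sqrt{\log(e+M^2/r)}$. These numbers sum over $j$ to at most $CR_\star$.

We check that the stage halves the bound on the Green function. For $y\in N$, the value $G_m(y,y)$ can drop by $\delta/2$ fewer than $2K$ times. So $m_y$ doubles at least $K$ times and ends up at least $4/r$, which gives $G_m(y,y)\le r/4$. Now $G_m(x,x)$ is the effective resistance from $x$ to $\varrho$ after the conductances $m$ to the root have been added. The triangle inequality, Rayleigh's monotonicity and the maximality of $N$ give $G_m(x,x)\le r/2$ for all $x$. Since $G_m(x,x)\ge(A_{xx}+m_x)^{-1}$, this also shows that all coordinates of $m$ tend to infinity.
\end{proof}

\subsection{Networks with a heat-kernel bound}
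Here a constant killing rate is enough.

\begin{proof}[Proof of Proposition~\ref{prop-sch} under \eqref{E:heat}]
Take $m(s)\equiv s$, so that $\mu\equiv1$, and put $B(s):=\max_x\sum_yG_s(x,y)^3$. Then $\mu(S(g))\le B(s)/g^3$. Lemma~\ref{lem-ell} with $p=3$ bounds \eqref{E:cake} by
\[
\int_0^\infty\min\bigl\{s^{-1},\,3\Lambda B(s)g^{-2}\bigr\}\,dg\le4\Lambda\sqrt{B(s)/s}=:\Lambda\beta(s).
\]
The bound $B(s)\le s^{-3}$ shows that $\int_1^\infty\beta\le4$. The bound $B(s)\le nR^3$ shows that the integral of $\beta$ over $[0,(nR)^{-1}]$ is at most $8R$.

For $(nR)^{-1}\le s\le1$, we write $G_s=\int_0^\infty e^{-su}e^{-uA}du$ and note that each row of $e^{-uA}$ sums to at most one. Its $\ell^3$-norm is thus at most its largest entry to the power $2/3$, and \eqref{E:heat} gives
\[
B(s)^{1/3}\le C\int_0^\infty e^{-su}\min\{1,u^{-d/3}\}\,du+Cn^{-2/3}s^{-1}.
\]
Consequently $\beta(s)\le C(s^{-1}+n^{-1}s^{-2})$ if $d=2$, and $\beta(s)\le C(s^{-1/2}\log^{3/2}(2/s)+n^{-1}s^{-2})$ if $d=3$. Integration over this range gives $C(R+\log n)$ and $C(R+1)$, respectively.
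\end{proof}

\section{The maximal local time}\label{sec-6}

We now return to the coupling \eqref{E:iso} and write $\Phi:=L_t+(h')^2$. The difficulty is that $h'$ might be atypically large at the maximizer of $\Phi$.

\subsection{Splitting the local time at a vertex}
Let $N_x$ be the number of excursions from $\varrho$ that contribute to $L_t$ and visit $x$. Put $B_x:=h'(x)^2/\Phi(x)$.

\begin{lemma}\label{lem-beta}
Let $x\in V$ and $N\ge1$. Given $N_x=N$, the ratio $B_x$ is independent of the whole field $\Phi$ and has the law ${\rm Beta}(\frac12,N)$. In particular, its conditional probability to exceed $s>0$ is at most $e^{-sN}$.
\end{lemma}

\begin{proof}
Put $g:=G(x,x)$. Start the walk at $x$, delete its excursions from $x$ that reach $\varrho$, and let $Z_r$ be the local time field when the time spent at $x$ is $r$. The process $(Z_r)_{r\ge0}$ has stationary independent increments and $Z_r(x)=r$. The first deleted excursion is independent of $Z$ and arrives at an independent exponential value of $r$ with mean $g$. If $Ee^{-\langle\lambda,Z_r\rangle}=e^{-r\Psi(\lambda)}$, then the Feynman--Kac formula gives $G_\lambda(x,x)=\int_0^\infty e^{-r\Psi(\lambda)-r/g}dr$. Thus $\Psi(\lambda)=1/G_\lambda(x,x)-1/g$.

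Cut each of the $N$ excursions at its first and last visit to $x$. This represents $L_t$ in law as $Y+Z_{\Gamma}$, where $Y(x)=0$, the variable $\Gamma$ is Gamma with shape $N$ and scale $g$, and $Y$, $\Gamma$ and $Z$ are independent.

Tilting the law of $h'$ by $e^{-\langle\lambda,(h')^2\rangle}$ changes its covariance to $G_\lambda/2$. Comparing the densities of $h'(x)$ before and after the tilt shows
\[
E\bigl(e^{-\langle\lambda,(h')^2\rangle}\bigm|h'(x)=y\bigr)=e^{-y^2\Psi(\lambda)}\,E\bigl(e^{-\langle\lambda,(h')^2\rangle}\bigm|h'(x)=0\bigr).
\]
So $(h')^2$ has a representation $Y'+Z'_{\Gamma'}$ of the same kind, with $\Gamma'$ of shape $\frac12$ and scale $g$.

The pair $(\Phi,B_x)$ therefore has the law of $(Y+Y'+Z_{\Gamma+\Gamma'},\,\Gamma'/(\Gamma+\Gamma'))$. The ratio is ${\rm Beta}(\frac12,N)$ and is independent of $\Gamma+\Gamma'$. The tail bound follows by comparison with ${\rm Beta}(1,N)$.
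\end{proof}

\subsection{Proofs of Theorem~\ref{thm-3} and Corollary~\ref{cor-freq}}
It remains to show that many excursions visit the maximizer of $\Phi$.

\begin{proof}[Proof of Theorem~\ref{thm-3}]
Let $\mathcal A$ be the event that both $\max h$ and $\max(-h)$ are within $\sqrt t/4$ of $M$. By Lemma~\ref{lem-gauss}, $P(\mathcal A^c)\le4e^{-t/16R}$. Let $x^\star$ be the a.s.\ unique maximizer of $\Phi$ on $\oV$. On $\mathcal A$,
\[
\sqrt{\Phi(x^\star)}=\sqrt t+\max h\in\bigl[M+\tfrac34\sqrt t,\ M+\tfrac54\sqrt t\,\bigr].
\]
Using $\sqrt{1-B}\ge1-B$, and with $B_\varrho=0$, we get on $\mathcal A$ that
\begin{equation}\label{E:gap}
0\le\sqrt t+\max h-\max\sqrt{L_t}\le\tfrac54(\sqrt t+M)B_{x^\star}.
\end{equation}

Put $j:=t/(32R)$. Keep each excursion from the root independently with probability $1/4$. The kept ones produce on $V$ a field $L'$ with the law of $L_{t/4}$, independent of $h'$. If $x^\star\ne\varrho$ and $N_{x^\star}\le j$, then all excursions through $x^\star$ are kept with conditional probability at least $4^{-j}$. In that case $L'+(h')^2$ equals $\Phi$ at $x^\star$. Lemma~\ref{lem-iso} at time $t/4$ and Lemma~\ref{lem-gauss} give
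\[
4^{-j}P\bigl(\mathcal A,\ x^\star\ne\varrho,\ N_{x^\star}\le j\bigr)\le P\bigl(\|\tfrac12\sqrt t+h\|\ge M+\tfrac34\sqrt t\,\bigr)\le2e^{-t/16R}.
\]
As $\log4<2$, the probability on the left is at most $2e^{-ct/R}$.

Since $x^\star$ is a function of $\Phi$, Lemma~\ref{lem-beta} yields
\[
\sum_{x\in V}P\bigl(x^\star=x,\ N_x>j,\ B_x>s\bigr)\le e^{-sj}\sum_{x\in V}P(x^\star=x)\le e^{-sj}.
\]
Take $s:=\frac45uR/t$ and use \eqref{E:gap}.
\end{proof}

We quote two results of Zhai \cite{Zhai} in our normalization. First, $\sqrt{L_t}$ is stochastically dominated by $(\sqrt t+h)^+$. Second, for simple random walk on a graph with edge set $E$, the cover time is concentrated around $2|E|M^2$, and in particular
\begin{equation}\label{E:cover}
\Bigl|\frac{\cov}{2|E|}-M^2\Bigr|\le C\bigl(M\sqrt R+R\bigr)
\end{equation}
with $C$ absolute.

\begin{proof}[Proof of Corollary~\ref{cor-freq}]
Take unit conductances and let the starting point be the root. The walk of rate one is a time change of $X$. At the time $T(t):=\sum_x\deg(x)L_t(x)$ we have $\mathcal T_{T(t)}=2|E|L_t$. Since $L_t(x)$ has mean $t$ and variance at most $2tR$, the time $T(t)$ has mean $2|E|t$ and standard deviation at most $2|E|\sqrt{2tR}$.

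Put $t:=T/(2|E|)$. The commute-time identity gives $|E|R\le\hit$, so $t/R\to\infty$. For each fixed $\eta\in(0,1)$, we thus have $T((1-\eta)t)\le T\le T((1+\eta)t)$ with probability tending to one. Theorem~\ref{thm-3} and Lemma~\ref{lem-gauss} show that $\max\sqrt{L_t}/(\sqrt t+M)\to1$ in probability, and the same holds at the times $(1\pm\eta)t$. By \eqref{E:cover}, $\sqrt{\cov/2|E|}=M+O(\sqrt R)$. Monotonicity in time now proves \eqref{E:freq}.

The minimum is covered by known arguments. At a minimizer $x$ of $L_t$, chosen independently of $h'$, \eqref{E:iso} gives $\sqrt{L_t(x)}\ge\sqrt t+\min h-|h'(x)|$, and $Eh'(x)^2\le R/2$. Zhai's domination gives the matching upper bound. So $\min\sqrt{L_t}=(\sqrt t-M)^++O(\sqrt R)$ in probability.

If $\hit=o(\cov)$, it follows that at $T=\vartheta\,\cov$,
\[
\frac{\max_x\mathcal T_T(x)}{\cov}\to(\sqrt\vartheta+1)^2\qquad\text{and}\qquad\frac{\min_x\mathcal T_T(x)}{\cov}\to\bigl((\sqrt\vartheta-1)^+\bigr)^2
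\]
in probability. By monotonicity, both limits are uniform for $\vartheta$ in bounded subsets of $[0,\infty)$. The ratio of the second limit to the first is increasing in $\vartheta\ge1$ and equals $\delta$ at $\sqrt\vartheta=(1+\sqrt\delta)/(1-\sqrt\delta)$. This gives \eqref{E:blanket}.
\end{proof}

\end{document}
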